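\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\AG}{\mathrm{AG}}
\newcommand{\ex}{\mathrm{ex}}

\begin{document}
\title{Upper bounds on the smallest size of a maximal intersecting family of $k$-sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.}
A family of $k$-element sets is maximal intersecting if every two members meet and no further $k$-set can be added without losing this property. Let $m(k)$ be the smallest size of such a family. Finding its order of growth is a problem of Meyer from 1974. We prove the following bounds, in which $c_0$ and $c$ are absolute constants:
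\begin{align*}
&(a)~~m(q+r)\le(q+1)\tbinom{2r}{r},\quad q\text{ a large prime power},\quad
c_0\ln q\le\tfrac12\tbinom{2r}{r}\le\ln^2q;\\
&(b)~~m(k)\le ck\ln k,\quad k\ge2\text{ arbitrary}.
\end{align*}
Since $m(k)\ge k$, it follows that $m(k)=k^{1+o(1)}$. The earlier upper bounds are quadratic for special $k$ and of order $k^5$ for arbitrary $k$. Bound $(b)$ gives Kahn's conjecture $m(k)=O(k)$ up to the factor $\ln k$; we do not remove this factor.

The members of our families are unions of lines of affine planes and a few additional elements. The lines are chosen one at a time by averaging. The additional elements prevent the lines that were not chosen from giving new members. To reach every $k$, we lift a weighted starting family of bounded size, replacing each of its elements by a plane.

\section{Introduction}

A \emph{$k$-set} is a set with $k$ elements, and $\#S$ is the cardinality of $S$. A family of sets is \emph{intersecting} if every two of its members have a common element. A \emph{cover} of a family is a set that meets all its members. The smallest size of a cover is the \emph{covering number}.

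\begin{definition}\label{def:max}
A finite intersecting family $\F$ of $k$-sets is \emph{maximal} if it has the following two equivalent properties.

\textbf{(i)} Every $k$-set not in $\F$, including those that contain new elements, is disjoint from some member of $\F$.

\textbf{(ii)} Every cover of $\F$ with at most $k$ elements is a member of $\F$.
\end{definition}

The properties are equivalent because a cover with fewer than $k$ elements extends to infinitely many $k$-sets. In particular, a maximal family has covering number $k$, and so it has at least $k$ members.

\begin{definition}
The number $m(k)$ is the smallest size of a maximal intersecting family of $k$-sets.
\end{definition}

Two standard examples are the $k$-subsets of a $(2k-1)$-set and the lines of a projective plane of order $k-1$. Maximal intersecting families are also called maximal $k$-cliques. They are closely related to blocking sets in finite planes, and they are independent dominating sets in Kneser graphs.

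The problem of estimating $m(k)$ is due to Meyer \cite{Meyer} and was also studied by Erd\H{o}s and Lov\'asz \cite{EL}. The known lower bounds are linear in $k$. The best upper bounds that we know of have the forms
\begin{equation}\label{eq:known}
m(k)\le\left(\tfrac12+o(1)\right)k^2\ \text{ for special }k,\qquad
m(k)\le k^5\ \text{ for arbitrary }k;
\end{equation}
see Section~\ref{sec:known}. Kahn \cite{Kahn94} conjectured that $m(k)=O(k)$. We prove
\begin{equation}\label{eq:new}
m(k)\le ck\ln k\quad\text{for every }k\ge2.
\end{equation}
This determines the exponent in Meyer's problem. It does not decide whether the logarithm is necessary.

For other problems on small saturated configurations, bounds within a power of the logarithm are already available. For complete arcs they are due to Kim and Vu \cite{KV} and to Schillewaert and Verstraete \cite{SV}. For saturating sets and covering codes of codimension $tR+1$ and radius $R$, they are due to Davydov, Marcugini and Pambianco \cite{DMP}.

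Our scheme resembles that of \cite{DMP}. In that paper a set is built step by step. Each step adds a leading point that is at least as good as the average point of a hyperplane, so the number of uncovered points decays geometrically. A lift then replaces each column of a starting code by a large block. Property (i) of Definition~\ref{def:max} is also a covering condition, with disjointness in the role of linear dependence. Similarly, we choose leading lines by averaging over parallel classes, and we lift a starting family by replacing each element with a plane. No theorem of \cite{DMP} is used in the proofs.

Three ideas used here have earlier sources. The use of few random lines to exclude small covers goes back to \cite{EL} and to Kahn \cite{Kahn92}, and our counting lemma (Lemma~\ref{lem:count}) follows the approach of \cite{Kahn92}. Complementary pairs of $r$-subsets of a $2r$-set appear in \cite{EL}, where a new point is attached to each pair; we attach lines to them. Building a large family over a plane of fixed order whose points have two different weights is an idea from \cite{Kahn94}.

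Section~\ref{sec:known} recalls the known bounds, and Section~\ref{sec:main} states the new ones. The construction is given in Section~\ref{sec:constr}. Sections~\ref{sec:plane} and~\ref{sec:est} contain the estimates, and Section~\ref{sec:max} proves maximality. In Section~\ref{sec:all} we build starting families for arbitrary $k$ and finish the proof.

\section{The known bounds}\label{sec:known}

\subsection{Bounds on $m(k)$}

Meyer conjectured that $m(k)\ge k^2-k+1$, the size of a projective plane. F\"uredi \cite{Fur} disproved this by showing that $m(2q)\le3q^2$ when a plane of order $q$ exists. Boros, F\"uredi and Kahn \cite{BFK} obtained the first bound of \eqref{eq:known} for an infinite sequence of values $k=q+1$, where $q$ is a prime power. The second bound of \eqref{eq:known} is due to Blokhuis \cite{Blo}. In the other direction, $m(k)\ge3k$ for $k\ge4$ \cite{DDFL}.

\subsection{Intersecting families with covering number $k$}

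If maximality is weakened to the condition that the covering number is $k$, much smaller families are known. Kahn \cite{Kahn92} showed that $O(q\ln q)$ random lines of a plane of order $q$ have covering number $q+1$. He later constructed intersecting families of $O(k)$ sets of size $k$ with covering number $k$ \cite{Kahn94}.

These results do not bound $m(k)$, since one must also control all covers of size exactly $k$. For instance, every line of a projective plane covers every family of its lines. Even if the family has no other small covers, its only maximal extension is the whole plane.

\section{The main new results}\label{sec:main}

\begin{notation}\label{not}
We use the following notation.
\begin{itemize}
\item $[a]=\{1,\dots,a\}$, and $\AG(2,q)$ is the affine plane over the field with $q$ elements.
\item A line is \emph{external} to a point set $T$ if it misses $T$, and a \emph{secant} if it contains at least two points of $T$. The number of external lines is $M(T)$.
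\item For a positive integer $r$, we put $D=\frac12\binom{2r}{r}$.
\item $c_0=10^{50}$. No attempt is made to optimize constants.
\item ``Large'' means greater than an absolute constant. The constants implied by $O(\cdot)$ are absolute.
\end{itemize}
\end{notation}

\begin{theorem}\label{th:main}
There is an absolute constant $c$ for which the following statements hold.
\begin{description}
\item[(i)] \emph{(Bound from one plane)} If $q$ is a large prime power and $c_0\ln q\le D\le\ln^2q$, then
\[
m(q+r)\le(q+1)\binom{2r}{r}.
\]
\item[(ii)] \emph{(Bound for arbitrary $k$)} For every $k\ge2$ we have $m(k)\le ck\ln k$. Consequently,
\[
\lim_{k\to\infty}\frac{\ln m(k)}{\ln k}=1.
\]
\item[(iii)] \emph{(Kneser graphs)} For $k\ge2$ and $v\ge ck^2$, the Kneser graph on the $k$-subsets of $[v]$ has an independent dominating set with at most $ck\ln k$ vertices.
\end{description}
\end{theorem}

Part (i) is proved in Section~\ref{sec:max}, and parts (ii) and (iii) in Section~\ref{sec:all}.

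\section{A construction of maximal intersecting families}\label{sec:constr}

\subsection{The lift of a starting family}

Let $Z$ be a finite set whose elements $z$ have positive weights $q_z$. The weight of a subset is the sum of the weights of its elements.

\begin{definition}\label{def:start}
Let $\gamma>0$. An intersecting family $\B$ of subsets of $Z$ is an \emph{$(n,\gamma)$-family} if all elements have weight at least $\gamma$, all members have weight $n$, and every cover $C\subseteq Z$ that is not a member has weight at least $n+\gamma$.

For an integer $Q$, a \emph{starting family with parameters $(n,Q)$} is an $(n,Q/3)$-family in which all weights are prime powers between $Q$ and $4Q$, and
\[
n\le14Q,\qquad \#Z\le61,\qquad \#\B\le144,\qquad \#B\le7\ \text{ for all }B\in\B.
\]
\end{definition}

If $z\in B\in\B$, then $B\setminus\{z\}$ has weight less than $n$, so it is not a cover. Therefore
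\begin{equation}\label{eq:tangent}
\text{for all }z\in B\in\B\text{ there is }B'\in\B\text{ with }B'\cap B=\{z\}.
\end{equation}

Until the end of Section~\ref{sec:max}, we fix a starting family $\B$ with $Q$ large and an integer $r$ such that
\begin{equation}\label{eq:D}
c_0\ln Q\le D\le\ln^2Q.
\end{equation}
We put $k=n+r$. As $Q\to\infty$, we have $r\to\infty$, $r=O(\ln\ln Q)$ and $D/r^2\to\infty$. In particular, $k\le15Q$.

For each $z\in Z$, let $X_z$ be a copy of $\AG(2,q_z)$. Assign to each of its $q_z+1$ directions $d$ an \emph{index} $\pi(d)\in[Q+1]$, so that in each plane every index is used at least once and at most four times. Directions of different planes are regarded as different.

For each $j\in[Q+1]$, let $Y_j$ be a $2r$-set. Its $r$-subsets form $D$ complementary pairs. Number these pairs from $1$ to $D$, and let $i(A)$ be the number of the pair containing $A$. The ground set $X$ is the disjoint union of all $X_z$ and all $Y_j$. Thus
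\begin{equation}\label{eq:X}
\#X\le1000Q^2,
\end{equation}
and $X$ has at most $Q^{3t}$ subsets of size at most $t$, for every integer $t\ge0$.

Suppose that, for every direction $d$ and every $i\in[D]$, a line $\ell(d,i)$ with direction $d$ has been chosen. Repetitions are allowed. The \emph{lifted family} $\F$ consists of all sets
\begin{equation}\label{eq:member}
A\cup\bigcup_{z\in B}\ell\bigl(d_z,i(A)\bigr),
\end{equation}
where $B\in\B$, $j\in[Q+1]$, $A$ is an $r$-subset of $Y_j$, and $d_z$ is a direction of $X_z$ with index $j$ for each $z\in B$. We call $B$ the \emph{base} of the member \eqref{eq:member}.

\begin{lemma}\label{lem:int}
For every choice of the lines, $\F$ is an intersecting family of $k$-sets, and $\#\F\le144\cdot4^7(Q+1)\binom{2r}{r}$.
\end{lemma}

\begin{proof}
The two statements on sizes follow from \eqref{eq:member}. Take two members, with $r$-sets $A$ and $A'$. Their bases share an element $z$. If their lines in $X_z$ have different directions, these lines meet. Otherwise $A$ and $A'$ lie in the same $Y_j$. If $i(A)=i(A')$, the two lines coincide. If $i(A)\ne i(A')$, then $A$ and $A'$ are not complementary, so they meet.
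\end{proof}

\begin{example}\label{ex:one}
A single element of prime power weight $q$ gives a starting family with parameters $(q,q)$. Here we identify directions with their indices. The members of $\F$ are the $(q+1)\binom{2r}{r}$ sets $\ell(d,i(A))\cup A$ with $A\subset Y_d$.

This case shows the role of the sets $Y_d$. A line $L$ with direction $d$ meets all members with other directions. An $r$-set $A\subset Y_d$ meets all members with direction $d$ except the one containing $Y_d\setminus A$. Hence $L\cup A$ is a cover only if $L=\ell(d,i(A))$, that is, only if $L\cup A$ is already a member.
\end{example}

\subsection{Near sets, far sets and defects}

For $T\subseteq X$, put $T_z=T\cap X_z$ and
\[
C(T)=\{z\in Z:\ \#T_z\ge0.99\,q_z\}.
\]
If $C(T)\in\B$, we also put
\[
s(T)=\max_{z\in C(T)}\left\lceil M(T_z)/q_z\right\rceil,
\]
where external lines are counted in $X_z$. A set $T\subseteq X$ with $\#T\le k$ is \emph{near} if $C(T)\in\B$ and $s(T)\le r$. Otherwise it is \emph{far}. These notions do not depend on the chosen lines.

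For a choice of the lines, a \emph{defect} is any of the following objects:
\begin{description}
\item[(D1)] a far set that is a cover of $\F$;
\item[(D2)] a line that equals $\ell(d,i)$ for at least three values of $i$;
\item[(D3)] a point of one of the planes that lies on $\ell(d,i)$ for fewer than $D/2$ pairs $(d,i)$;
\item[(D4)] two points of different planes that have at least five common labels.
\end{description}
Here a pair $(j,i)$ is a \emph{label} of a point if the point lies on $\ell(d,i)$ for some direction $d$ with index $j$.

\subsection{An iterative process and the choice of the leading line}\label{subsec:iter}

Order the pairs $(d,i)$ arbitrarily, and choose one line $\ell(d,i)$ in each step. After $w$ steps, let $\Phi_w$ be the average number of defects over all ways of choosing the remaining lines.

Let $(d,i)$ be the next pair. Each line with direction $d$ gives a possible value of $\Phi_{w+1}$, and the mean of these values is $\Phi_w$. As the \emph{leading line} $\ell(d,i)$ we take a line for which
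\begin{equation}\label{eq:lead}
\Phi_{w+1}\le\Phi_w.
\end{equation}
After the last step, $\Phi_w$ is the actual number of defects. So the process ends without defects if $\Phi_0<1$. The next two sections prove this inequality.

\section{Estimates for plane sets with few external lines}\label{sec:plane}

In this section $T$ is a subset of $\AG(2,q)$, and we write $N=\#T$ and $M=M(T)$. Every direction has at least $q-N$ external lines, so
\begin{equation}\label{eq:size}
M\le sq\quad\text{implies}\quad N\ge q-s.
\end{equation}
Counting incidences gives
\begin{equation}\label{eq:ex}
\ex(T):=\sum_{\ell\text{ secant}}\bigl(\#(\ell\cap T)-1\bigr)=(N-q)(q+1)+M.
\end{equation}

\begin{lemma}\label{lem:line}
If $N\ge2$, there is a line $L$ such that
\[
\#(T\setminus L)\le\frac{\ex(T)^2}{N(N-1)}.
\]
\end{lemma}

\begin{proof}
Let $L$ contain the largest possible number $\kappa$ of points of $T$. Counting ordered pairs of points of $T$ gives $N(N-1)\le\kappa\,\ex(T)$. The lines other than $L$ that pass through a point of $L\cap T$ contribute $\kappa\cdot\#(T\setminus L)$ to $\ex(T)$. Hence $\#(T\setminus L)\le\ex(T)/\kappa$, and the assertion follows.
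\end{proof}

\begin{lemma}\label{lem:count}
Let $q$ be large and let $s$ be a positive integer. At most $q^{800s}$ sets $T$ satisfy $N\le q+s$ and $M\le sq$.
\end{lemma}

\begin{proof}
The number of subsets of the plane with at most $325s$ points is at most
\begin{equation}\label{eq:small}
(q^2+1)^{325s}\le q^{700s}.
\end{equation}
This settles the case $s>q/324$. From now on, let $s\le q/324$.

Fix a set $T$ as in the statement. For $p\in T$, let $\sigma(p)$ be the number of secants through $p$, and let $S(p)$ be their union. Then $T\subseteq S(p)$. We show that $T$ differs little from the intersection of a few sets $S(p)$.

By \eqref{eq:size} and \eqref{eq:ex},
\[
\sum_{p\in T}\sigma(p)\le2\,\ex(T)\le6sq\le7sN.
\]
Therefore $T'=\{p\in T:\sigma(p)\le14s\}$ has at least $N/2\ge q/3$ points.

For a point $x$, let $e(x)$ be the number of external lines through $x$. The mean of $e(x)$ is $\bar e=M/q\le s$. Two lines have at most one common point, so $\sum_xe(x)(e(x)-1)\le M^2$. This gives
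\begin{equation}\label{eq:var}
\sum_x(e(x)-\bar e)^2\le Mq\le sq^2.
\end{equation}

For $x\notin T$, let $\theta(x)$ be the proportion of points $p\in T'$ with $x\in S(p)$. Exactly $q+1-e(x)$ lines through $x$ meet $T$. Hence at most $2(N-q-1+e(x))$ points of $T$ lie on secants through $x$, and
\[
\theta(x)\le\frac{6(s+e(x))}{q}.
\]
Put $\rho=18s/q$, so that $1/q<\rho\le1/18$. If $e(x)\le2s$, then $\theta(x)\le\rho$. If $e(x)>2s$, then $\theta(x)\le18(e(x)-\bar e)/q$. By \eqref{eq:var}, the sum of $\theta(x)^2$ over the points of the second kind is at most $324s$.

Let $h=\lceil2\ln q/\ln(1/\rho)\rceil$. Then $2\le h\le3\ln q/\ln(1/\rho)$. Choose $p_1,\dots,p_h\in T'$ uniformly and independently. The expected number of points of $\bigcap_aS(p_a)$ outside $T$ is
\[
\sum_{x\notin T}\theta(x)^h\le q^2\rho^h+324s\le325s.
\]
Thus, for some choice of the points $p_a$, the set $T$ is obtained from $\bigcap_aS(p_a)$ by deleting at most $325s$ points.

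Each $S(p_a)$ is specified by a point and at most $14s$ directions. There are at most $(q/s)^{14s}$ such sets of directions. Also $q\le(q/s)^s$, because $s\ln(q/s)$ increases for $1\le s\le q/3$. So there are at most $(q/s)^{16s}$ possibilities for each $S(p_a)$. Since $q/s=18/\rho\le\rho^{-2}$, we have $(q/s)^h\le q^6$. Hence there are at most $q^{96s}$ possibilities for the intersection. Multiplying by \eqref{eq:small} proves the lemma.
\end{proof}

\section{Estimates of the average number of defects}\label{sec:est}

The number $\Phi_0$ is the expected number of defects when all lines $\ell(d,i)$ are chosen independently, each uniformly among the lines with direction $d$. Probabilities in this section refer to this choice.

\begin{lemma}\label{lem:shape}
Let $T\subseteq X$ and $\#T\le k$.
\begin{description}
\item[(i)] If $C(T)$ is a cover of $\B$, then $C(T)\in\B$.
\item[(ii)] Let $C(T)=B\in\B$ and $s\ge\max\{s(T),r\}$. Then
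\[
q_z-s\le\#T_z\le q_z+8s\quad\text{for all }z\in B,
\]
and at most $8s$ elements of $T$ lie outside $\bigcup_{z\in B}X_z$.
\end{description}
\end{lemma}

\begin{proof}
(i) The weight of $C(T)$ is at most $(n+r)/0.99$. This is less than $n+Q/3$, since $n\le14Q$ and $Q$ is large. Now apply Definition~\ref{def:start}.

(ii) The lower bound is \eqref{eq:size}. The other two assertions follow from it, because $\#B\le7$ and $\#T\le r+\sum_{z\in B}q_z$.
\end{proof}

For $T\subseteq X$, put $J(T)=\{j:\#(T\cap Y_j)\ge64\}$. For a direction $d$ of $X_z$, let $\mu_T(d)$ be the proportion of lines with direction $d$ that are external to $T_z$. Note that
\begin{equation}\label{eq:mu}
\mu_T(d)\ge10^{-2}\quad\text{if }z\notin C(T).
\end{equation}

\begin{lemma}\label{lem:prob}
Let $T\subseteq X$ and $B'\in\B$. For all $z\in B'$ and $j\notin J(T)$, let $d_z(j)$ be a direction of $X_z$ with index $j$. Put
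\[
W=\sum_{j\notin J(T)}\ \prod_{z\in B'}\mu_T(d_z(j)).
\]
Then $T$ is a cover of $\F$ with probability at most $Q^{-10^{19}W}$.
\end{lemma}

\begin{proof}
Let $j\notin J(T)$ and $u=\#(T\cap Y_j)\le63$. Since $r$ is large, the proportion of $r$-subsets of $Y_j$ that miss $T$ is
\[
\prod_{a=0}^{u-1}\frac{r-a}{2r-a}\ge3^{-63}.
\]
Let $I_j$ be the set of numbers $i(A)$ of these subsets. By \eqref{eq:D},
\[
\#I_j\ge3^{-63}D\ge10^{19}\ln Q.
\]

For $i\in I_j$, consider the event that all lines $\ell(d_z(j),i)$ with $z\in B'$ miss $T$. Its probability is $\prod_{z\in B'}\mu_T(d_z(j))$. If it occurs, some member of $\F$ is disjoint from $T$. The events for different pairs $(j,i)$ depend on disjoint sets of choices, so they are independent. The inequality $1-x\le\exp(-x)$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:phi}
For large $Q$ we have $\Phi_0<1$.
\end{proposition}

\begin{proof}
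We show that the expected number of defects of each kind tends to $0$ as $Q\to\infty$. By Lemma~\ref{lem:shape}(i), every far set belongs to one of the following two cases.

\smallskip
\emph{(D1), when $C(T)$ is not a cover of $\B$.} Take $B'\in\B$ disjoint from $C(T)$. We have $\#J(T)\le k/64\le Q/2$. By \eqref{eq:mu}, any choice of directions in Lemma~\ref{lem:prob} gives $W\ge10^{-14}Q/2$. So $T$ is a cover with probability at most $Q^{-50000Q}$. There are at most $Q^{3k}\le Q^{45Q}$ sets $T$, and their total contribution tends to $0$.

\smallskip
\emph{(D1), when $C(T)=B\in\B$ and $s=s(T)>r$.} By Lemma~\ref{lem:shape}(ii), we can apply Lemma~\ref{lem:count}, with $8s$ in place of $s$, to each $T_z$ with $z\in B$. At most $8s$ further elements of $T$ remain to be specified. Hence the number of sets $T$ with a given value of $s$ is at most
\begin{equation}\label{eq:numT}
144\cdot(4Q)^{7\cdot6400s}\cdot Q^{24s}\le Q^{50000s}.
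\end{equation}

Fix such a set $T$. Choose $z\in B$ with $M(T_z)>(s-1)q_z$, and choose $B'$ as in \eqref{eq:tangent}. By Lemma~\ref{lem:shape}(ii), $\#J(T)\le s/8$. So at most $s/2$ directions of $X_z$ have their index in $J(T)$. The other directions therefore contain at least
\[
(s-1)q_z-\tfrac12sq_z\ge\tfrac14sq_z
\]
external lines. For $j\notin J(T)$, let $d_z(j)$ maximize $\mu_T$ among the at most four directions of $X_z$ with index $j$. Then $\sum_j\mu_T(d_z(j))\ge s/16$.

The other elements of $B'$, of which there are at most six, lie outside $C(T)$. Choose the directions in their planes arbitrarily. By \eqref{eq:mu}, $W\ge10^{-12}s/16$. So $T$ is a cover with probability at most $Q^{-100000s}$. By \eqref{eq:numT}, the total contribution of this case is at most $\sum_{s>r}Q^{-50000s}$, which tends to $0$.

\smallskip
\emph{(D2).} There are $O(Q^2)$ lines. Each is chosen at least three times with probability at most $(D/Q)^3$. The contribution is $O(D^3/Q)$.

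\smallskip
\emph{(D3).} For a point of $X_z$, the number of pairs $(d,i)$ with $\ell(d,i)$ passing through it is binomial, with mean $(q_z+1)D/q_z\ge D$. By the Chernoff bound, it is less than $D/2$ with probability at most $\exp(-D/8)$. The contribution is $O(Q^2\exp(-D/8))$.

\smallskip
\emph{(D4).} Fix two points of different planes. A given pair $(j,i)$ is a label of both with probability at most $16/Q^2$. These events are independent for the $(Q+1)D$ pairs $(j,i)$. So five of them occur with probability $O(D^5/Q^5)$. There are $O(Q^4)$ pairs of points, and the contribution is $O(D^5/Q)$.

\smallskip
By \eqref{eq:D}, the last three contributions also tend to $0$.
\end{proof}

\section{An upper bound on $m(n+r)$}\label{sec:max}

\begin{theorem}\label{th:lift}
Let $\B$ be a starting family with parameters $(n,Q)$, where $Q$ is large, and let $r$ satisfy \eqref{eq:D}. Then the process of Subsection~\ref{subsec:iter} gives a maximal intersecting family $\F$ of $(n+r)$-sets. In particular,
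\[
m(n+r)\le144\cdot4^7(Q+1)\binom{2r}{r}.
\]
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:phi} and \eqref{eq:lead}, the chosen lines have no defects. Let $T$ be a cover of $\F$ with $\#T\le k$. By Lemma~\ref{lem:int} and Definition~\ref{def:max}(ii), it suffices to prove that $T\in\F$. We may assume that $T\subseteq X$: otherwise we apply the argument to the cover $T\cap X$, which then has $k$ elements and so equals $T$.

There is no defect (D1), so $T$ is near. Put $B=C(T)$. For $z\in B$, Lemma~\ref{lem:shape}(ii) with $s=r$ and formula \eqref{eq:ex} give
\[
\#T_z\ge q_z-r,\qquad \ex(T_z)\le8r(q_z+1)+rq_z\le10rq_z.
\]
By Lemma~\ref{lem:line}, there is a line $L_z\subset X_z$ with $\#(T_z\setminus L_z)\le101r^2$. Put
\[
E=T\setminus\bigcup_{z\in B}L_z.
\]
Then $\#E\le707r^2+8r\le715r^2$.

\smallskip
\emph{Step 1: $L_z\subseteq T$ for all $z\in B$.}
Suppose that $p\in L_z\setminus T$, and take $B'$ as in \eqref{eq:tangent}. There are no defects (D2) or (D3). So there are at least $D/2-2$ pairs $(d,i)$ with $p\in\ell(d,i)$ and $\ell(d,i)\ne L_z$. For each of these pairs, choose a member $F(d,i)$ of the form \eqref{eq:member} with base $B'$, with $d_z=d$ and with $i(A)=i$.

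This member meets $\bigcup_{y\in B}L_y$ only in $p$. It must therefore contain an element $x\in E$. We bound the number of pairs $(d,i)$ for which a given $x$ lies in $F(d,i)$.
\begin{itemize}
\item If $x\in X_z$, then $\ell(d,i)$ is the line through $p$ and $x$. There are at most $2$ pairs, since there is no defect (D2).
\item If $x\in Y_j$, then $d$ has index $j$, and $\ell(d,i)$ is the line through $p$ with direction $d$. There are at most $4\cdot2=8$ pairs.
\item If $x$ lies in another plane, then $(\pi(d),i)$ is a common label of $p$ and $x$. There are at most $4\cdot4=16$ pairs, since there is no defect (D4).
\end{itemize}
Hence $D/2-2\le16\cdot715r^2$. This is false for large $Q$, and Step~1 is proved.

The lines $L_z$ have $n$ points in total, so now $\#E\le r$.

\smallskip
\emph{Step 2: $T$ has the form \eqref{eq:member}.}
Fix $z\in B$. Let $d_z$ be the direction of $L_z$, and put $j=\pi(d_z)$. Take $B'$ as in \eqref{eq:tangent}, and fix a direction with index $j$ in the plane of each other element of $B'$. With this base and these directions, formula \eqref{eq:member} gives a member $F(A)$ for every $r$-subset $A$ of $Y_j$.

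Put $t=r-\#(E\cap Y_j)$. Exactly $\binom{r+t}{r}$ of the sets $A$ miss $E$. For each of them, $F(A)$ meets $L_z$ or contains an element of $E\setminus Y_j$.

The member $F(A)$ meets $L_z$ only if $\ell(d_z,i(A))=L_z$. As there is no defect (D2), this holds for at most two values of $i(A)$, and hence for at most four sets $A$. For the same reason, each of the at most $t$ elements of $E\setminus Y_j$ lies in at most four members $F(A)$. Therefore
\[
1+rt\le\binom{r+t}{r}\le4+4t.
\]
Since $r\ge8$, this forces $t=0$. Thus $E$ is an $r$-subset of $Y_j$. In particular, the index $j$ is the same for all $z\in B$.

Finally, the member $F(Y_j\setminus E)$ is disjoint from $E$, so it meets $L_z$. As $i(Y_j\setminus E)=i(E)$, we obtain $L_z=\ell(d_z,i(E))$. This holds for every $z\in B$. Hence
\[
T=E\cup\bigcup_{z\in B}\ell(d_z,i(E))\in\F.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(i)]
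Apply Theorem~\ref{th:lift} to the starting family of Example~\ref{ex:one}. In that case $\#\F=(q+1)\binom{2r}{r}$.
\end{proof}

\section{Upper bounds on $m(k)$ for arbitrary $k$}\label{sec:all}

Condition \eqref{eq:D} allows only $O(\ln\ln Q)$ values of $r$, which is not enough to fill the gaps between prime powers. We therefore need starting families for a denser set of weights $n$.

\begin{lemma}\label{lem:ag}
Let $\Hc$ be a $(b,\gamma)$-family on $g$ elements, and let $a+\gamma\le b\le2a-\gamma$. Then there is a $(3a+b,\gamma)$-family with $12\,\#\Hc$ members on $9+4g$ elements. Nine of the elements have weight $a$, and the others have the weights occurring in $\Hc$. Each member has three elements more than some member of $\Hc$.
\end{lemma}

\begin{proof}
Give the nine points of $\AG(2,3)$ weight $a$; note that $a\ge2\gamma$. For each of the four directions, take a separate copy of $\Hc$. The members of the new family are the unions of a line and a member of the copy that belongs to its direction. This family is intersecting, and its members have weight $3a+b$.

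Let $C$ be a cover, and let $P$ be the set of its points in $\AG(2,3)$. Let $f$ be the number of copies of $\Hc$ covered by $C$. If the copy of a direction is not covered, then $P$ meets all three lines with that direction.
\begin{itemize}
\item If $f=4$, the weight of $C$ is at least $4b\ge3a+b+\gamma$.
\item If $f\in\{2,3\}$, then $\#P\ge3$, and the weight is at least $3a+2b\ge3a+b+\gamma$.
\item If $f=0$, then $P$ meets every line. Any five points of $\AG(2,3)$ contain a line, so $\#P\ge5$. The weight is at least $5a\ge3a+b+\gamma$.
\item If $f=1$ and $\#P\ge4$, the weight is at least $4a+b\ge3a+b+\gamma$.
\end{itemize}

In the remaining case, $f=1$ and $\#P=3$. No two points of $P$ determine any of the three directions with uncovered copies. So $P$ is a line with the fourth direction. If $C$ is not a member, then either its part in the covered copy is not a member of that copy, or $C$ contains an element of another copy. In both cases its weight is at least $3a+b+\gamma$.
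\end{proof}

The next lemma is a form of Vinogradov's three primes theorem.

\begin{lemma}\label{lem:primes}
Let $n$ be large and coprime to $6$, and put $x=n/27$. There are prime powers $q_1,q_2,q_3$ with $3q_1+3q_2+q_3=n$ and
\begin{equation}\label{eq:box}
|q_1-6x|\le0.06x,\qquad|q_2-2x|\le0.02x,\qquad|q_3-3x|\le0.03x.
\end{equation}
\end{lemma}

\begin{proof}
We use \cite[Theorem 1.8]{GT} for a single equation in three variables, a case in which it is classical and unconditional. Let $\Lambda$ be the von Mangoldt function. The theorem states that the sum of $\Lambda(q_1)\Lambda(q_2)\Lambda(q_3)$ over the integer solutions in the box \eqref{eq:box} equals
\[
\alpha_\infty\prod_p\alpha_p+o(n^2).
\]
Here $\alpha_\infty$ is the number of these solutions, which is at least a positive constant times $n^2$. The local factor $\alpha_p$ is $(p/(p-1))^3$ times the proportion of solutions modulo $p$ with no zero coordinate.

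We have $\alpha_2=2$, $\alpha_3=3/2$, and $\alpha_p\ge1-(p-1)^{-2}$ for $p\ge5$. So the product is bounded away from $0$, and the sum is positive for large $n$.
\end{proof}

\begin{proposition}\label{prop:start}
For every large $n$ coprime to $6$, there is a starting family with parameters $(n,Q)$, where $n/14\le Q\le n$.
\end{proposition}

\begin{proof}
Take $q_1,q_2,q_3$ from Lemma~\ref{lem:primes}, and put $Q=q_2$ and $\gamma=Q/3$. By \eqref{eq:box}, we have $\gamma<0.7x$ and $n\le14Q$, and all three numbers lie between $Q$ and $4Q$.

A single element of weight $q_3$ forms a $(q_3,\gamma)$-family. Apply Lemma~\ref{lem:ag} to it with $(a,b)=(q_2,q_3)$. Then apply the lemma to the resulting family with $(a,b)=(q_1,3q_2+q_3)$. In both steps, $b-a$ and $2a-b$ exceed $0.9x$, so the hypotheses hold. We obtain an $(n,Q/3)$-family on $61$ elements that has $144$ members, each with $7$ elements.
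\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(ii) and (iii)]
Let $k$ be large, and let $r_0$ be the least integer with $\frac12\binom{2r_0}{r_0}\ge c_0\ln k$. Choose $r$ with $r_0\le r\le r_0+5$ such that $n=k-r$ is coprime to $6$. The ratio of consecutive central binomial coefficients is less than $4$. Hence
\[
c_0\ln k\le D\le4^6c_0\ln k.
\]
Proposition~\ref{prop:start} gives a starting family with parameters $(n,Q)$, where $n/14\le Q\le k$. Condition \eqref{eq:D} holds because $k$ is large.

By Theorem~\ref{th:lift}, there is a maximal intersecting family of $k$-sets with $O(QD)=O(k\ln k)$ members. By \eqref{eq:X}, its ground set has $O(k^2)$ elements. For the finitely many remaining values of $k$, take all $k$-subsets of a $(2k-1)$-set and enlarge $c$. Together with $m(k)\ge k$, this proves (ii).

For (iii), embed the ground set in $[v]$. The family is an independent set of the Kneser graph because it is intersecting. It is dominating by Definition~\ref{def:max}(i).
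\end{proof}

\end{document}
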